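\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\bH}{\mathbb H}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bn}{\mathbf n}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\kh}[1]{\llbracket #1\rrbracket}

\begin{document}

\title{Surgery sums in the skein of the solid torus and exotic four-manifolds}
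\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sum the colored Jones polynomials of a Kirby diagram over all colors, with the weights of the Witten--Reshetikhin--Turaev surgery formula but at generic $q$. For a large class of diagrams the sum converges to a series with integer coefficients. We prove that this series is a diffeomorphism invariant of the four-manifold presented by the diagram, and that it distinguishes arbitrarily large families of homeomorphic compact contractible four-manifolds. Thus the colored Jones polynomial detects exotic smooth structures. The proof realizes the series as the Euler characteristic of a derived Kirby color in Khovanov homology.
\end{abstract}

\maketitle

\section{Introduction}
We study an infinite sum in the skein of the solid torus, inserted along the attaching circles of a four-manifold. Section~\ref{ssec:background} explains where the sum comes from, and Section~\ref{ssec:results} contains the statements.

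\subsection{Background and motivation}\label{ssec:background}
In the skein valued curve counts of Ekholm and Shende \cite{ES}, a holomorphic curve and its multiple covers contribute a series in the skein of a neighborhood of the boundary. Nakamura \cite{Nak} introduced BPS partition functions modelling these contributions and proved wall-crossing identities for them, including the pentagon identity for disks. Such identities can be applied any number of times, because they are graded by area and each degree involves only a finite sum.

Surgery leads to a closely related series which has no such grading. In the $U(N)$ specialization, Jacobi's triple product identity turns a product of two oppositely oriented disk partition functions into a multiple of the $(-1)$-framed \emph{Kirby color}, the sum of all colors weighted by their quantum dimensions. Inserting the Kirby color along a link is the surgery formula of Chern--Simons theory, continued to generic $q$. Sums of this kind occur in large $N$ duality \cite{AOSV}, in the theory of fivebranes on four-manifolds \cite{GGP}, and in the $\widehat Z$ series \cite{GPPV,GM}. The basic question is what such a sum is an invariant of. Kirby calculus does not settle this, since two convergent diagrams are in general joined only through divergent ones.

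At a root of unity the sum is finite and is determined by the boundary and the homology of the four-manifold \cite{RT,CKY}. More generally, semisimple field theories do not detect exotic oriented four-manifolds \cite{Reu}. A finite state sum detecting a non-orientable exotic pair was found by H\"ohn \cite{Hoe}. For oriented manifolds, Ren and Willis \cite{RW} detected exotic structures with the skein lasagna modules of Morrison, Walker and Wedrich \cite{MWW}; see also \cite{Nahm}. Those arguments use Khovanov homology groups or Rasmussen invariants. We show that for $SU(2)$ the infinite sum is an invariant of the \emph{smooth four-manifold}, and that it detects exotic structures by itself.

\subsection{Main results}\label{ssec:results}
All manifolds are oriented, and all diffeomorphisms and homeomorphisms preserve orientation. We use the Kauffman bracket with variable $A$, and put $q=-A^{-2}$ and $[n]=(q^n-q^{-n})/(q-q^{-1})$. A contractible circle has value $[2]$.

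A \emph{Kirby diagram} is a framed link $L=L_1\cup\dots\cup L_r$ in $G\times I$, where $G$ is a compact connected surface with non-empty boundary. It presents the four-manifold $X_L$ obtained from $G\times D^2\cong\natural^g S^1\times B^3$ by attaching $2$-handles along $L$. For $\bn\in\N_0^r$, let $\langle L;\bn\rangle\in\Z((A^{-1}))$ be the bracket of $L\subset\#^gS^1\times S^2$ with the Jones--Wenzl projector on $n_l$ strands inserted along $L_l$. If $G$ is a disk, this is the framed colored Jones polynomial. We consider
\begin{equation}\label{eq:Z}
Z(L)=\sum_{\bn\in\N_0^r}[n_1+1]\cdots[n_r+1]\,\langle L;\bn\rangle .
\end{equation}

Suppose that $L$ is obtained from a blackboard framed diagram $D$ on $G$ by adding $\kappa_l\ge0$ negative kinks to the $l$th component. Let $c(\bn)$ be the number of crossings of the $\bn$-cable of $D$. Let $\sigma(\bn)$ be the number of contractible circles in its all-$A$ state. Set $Q(\bn)=\sum_l\kappa_ln_l^2-c(\bn)$ and $|\bn|=\sum_l n_l$. We call $L$ \emph{negative} if $Q\ge0$ on $\N_0^r$ and
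\[
\tfrac12Q(\bn)+\sum_l(\kappa_l-1)n_l-\sigma(\bn)\longrightarrow\infty\qquad\text{as }|\bn|\to\infty .
\]
Since $\sigma$ grows at most linearly, every link is negative for all sufficiently negative framings. A knot in $S^3$ with a diagram having $c_-$ negative crossings is negative for every framing below $-2c_-$. The natural hypothesis for our theorem is weaker. We call it \emph{tame}, and it asks that \eqref{eq:Z} converge at the level of colored Khovanov homology (Definition~\ref{def:tame}).

\begin{thm}\label{thm:main}\leavevmode
\begin{itemize}
\item[(a)] \emph{(convergence)} Negative diagrams are tame. If $L$ is tame, then $Z(L)$ converges in $\Z((A^{-1}))$.
\item[(b)] \emph{(categorification)} To every Kirby diagram one can associate a bigraded complex $\Omega(L)$ whose homology is unchanged by isotopies, handle slides and cancelling $1$--$2$ pairs. If $L$ is tame, its homology is finite dimensional in each $q$-degree and its Euler characteristic is $Z(L)$.
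\item[(c)] \emph{(smooth invariance)} If $L$ and $L'$ are tame and $X_L$ is diffeomorphic to $X_{L'}$, then $H\Omega(L)\cong H\Omega(L')$. In particular,
\[
Z(L)=Z(L').
\]
\end{itemize}
\end{thm}

We may therefore write $Z(X)$ whenever $X$ has a tame diagram. Tameness is preserved by boundary connected sums, and $Z(X\natural X')=Z(X)Z(X')$.

In Section~\ref{sec:exotic} we define contractible manifolds $W_{v,w}$, for odd $v,w\ge3$, each with one $1$-handle and one $2$-handle. Let $m_v>0$ be the dimension of the space of invariants in the $v$th tensor power of the adjoint representation of $SU(2)$. Thus $m_3=1$ and $m_5=6$.

\begin{thm}\label{thm:exotic}\emph{(exotic structures)}
The manifolds $W_{v,w}$ and $W_{w,v}$ are homeomorphic and have tame diagrams, and
\[
Z(W_{v,w})=1+m_v\,q^{2v-4}+O(q^{2v-3}).
\]
Hence they are not diffeomorphic if $v\ne w$. For $0\le j\le p$, the boundary connected sum of $j$ copies of $W_{3,5}$ and $p-j$ copies of $W_{5,3}$ has $Z=1+jq^2+O(q^3)$. These $p+1$ contractible manifolds are homeomorphic and pairwise non-diffeomorphic.
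\end{thm}

\begin{rmk}
(1) Exotic contractible four-manifolds were first found by Akbulut and Ruberman \cite{AR}, and exotic Mazur manifolds by Hayden, Mark and Piccirillo \cite{HMP}, using gauge theory and Floer homology. The point of Theorem~\ref{thm:exotic} is that a Kauffman bracket calculation tells such manifolds apart.

(2) Our categories of surfaces are a version of those of Hogancamp, Rose and Wedrich \cite{HRW2}; for the annulus see also \cite{GHW}. The underived Kirby color is due to Manolescu and Neithalath \cite{MN} and to Hogancamp, Rose and Wedrich \cite{HRW1}. The construction of a derived Kirby color is proposed in \cite{HRW2}, together with the expectation that it has better finiteness properties. We treat $1$-handles as Rozansky \cite{Roz} and Willis \cite{Wil} do.

(3) We do not define $Z(X)$ for manifolds without a tame diagram. We expect an analogue of Theorem~\ref{thm:main} for the two-variable HOMFLY-PT skein, but we prove only the $SU(2)$ case.
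\end{rmk}

The complex $\Omega(L)$ exists whether or not \eqref{eq:Z} converges, so it can be carried through divergent diagrams. The remaining difficulty is that a diffeomorphism may require $3$-handles. Handle calculus then gives only an isomorphism
\[
H\Omega(L)\otimes E^{\otimes b}\cong H\Omega(L')\otimes E^{\otimes b},
\]
where $E$ is the homology associated with $S^2\times D^2$. The $q$-degrees of $E$ are unbounded below, so this factor cannot be cancelled directly. We cancel it after taking invariants under a unipotent group which acts on the Kirby color. In this way we need only the ordinary functoriality of Khovanov homology.

\subsection{Overview}
Section~\ref{sec:skein} sets up the skein categories. In Section~\ref{sec:kirby} we construct $\Omega(L)$ and study handle moves. Theorem~\ref{thm:main} is proved in Section~\ref{sec:Z}, and Theorem~\ref{thm:exotic} in Section~\ref{sec:exotic}.

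\section{The skein and its categorification}\label{sec:skein}
This section fixes conventions and collects the gluing formulas that we need.

\subsection{The skein of the solid torus}
The skein of the annulus is the polynomial ring on the core circle $V$. The closures $S_n$ of the Jones--Wenzl projectors form a basis, with $S_0=1$, $S_1=V$ and $VS_n=S_{n+1}+S_{n-1}$. To evaluate a link in $\#^gS^1\times S^2$, cut the strands through each $1$-handle, and cap the two sides by the sum over dual bases of the skein of the ball. In particular, $S_n$ evaluates to $\delta_{n,0}$ in $S^1\times S^2$.

\subsection{The category of a disk}
We work over $k=\mathbb F_2$. Complexes have a homological degree $i$ and a $q$-degree $j$, where $i,j\in\frac12\Z$ and $i-j\in\Z$. Differentials lower $i$ by one, and $t^iq^j$ denotes the grading shift. The Euler characteristic $\chi$ sends $t$ to $-1$ and $(tq)^{1/2}$ to $A^{-1}$. A complex is \emph{non-negative} if its homology lies in degrees $i,j\ge0$.

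Let $\cV$ be the derived $\infty$-category of such complexes. Boldface letters denote presentable $\cV$-linear $\infty$-categories, and functors between them are linear and preserve colimits; see \cite[Chapter 1]{GR}. We write $f^R$ for a right adjoint and $\int$ for a derived coend, computed by the bar construction. All filtrations are increasing, exhaustive and start at zero.

A \emph{marked surface} is a compact surface without closed components, with finitely many disjoint intervals chosen in its boundary. Its Bar-Natan category $\cB(F)$ has as objects the crossingless tangles in $F$ ending on these intervals. Morphisms are linear combinations of dotted cobordisms, modulo the local relations of $k[x]/(x^2)$ \cite{BN}. A cobordism $\Sigma$ with $d$ dots between tangles with $2p$ endpoints has $q$-degree $p-\chi(\Sigma)+2d$.

Let $\ev$ be the TQFT with value $q^{-1}k[x]/(x^2)$ on a circle. In a disk,
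\[
\Hom(S,T)=q^p\ev(\overline S\cup T),
\]
where the bar denotes reflection. Between tangles without circles, this space is non-negative, and its degree zero part consists of multiples of identities.

For a marked disk $D$, let $\bB(D)$ be the derived category of $\cB(D)$-modules. It is freely generated under colimits by $\cB(D)$, compatibly with tensor products. A tangle diagram $T$ gives an object $\kh T$ by the rule
\[
\kh{\text{crossing}}=\bigl((tq)^{1/2}\,(B\text{-smoothing})\longrightarrow(tq)^{-1/2}\,(A\text{-smoothing})\bigr).
\]
This is an invariant of framed tangles, and $\Hom(\kh S,\kh T)\simeq q^p\ev\kh{\overline S\cup T}$. Dotted tangle cobordisms induce maps whose homotopy classes are isotopy invariant and compatible with planar gluing \cite{BN}. Over $\mathbb F_2$ there is no sign ambiguity and no orientation is needed; see also \cite{LS}.

\subsection{The category of a surface}
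Let $\bB(m,n)$ be the category of a rectangle with $m$ endpoints on the left and $n$ on the right. Concatenation makes these into an enriched category $\bB$ with object set $\N_0$ and identities $1_n$. It acts on $\bB(D)$ at each marked interval.

Cut a marked surface $F$ into disks along disjoint arcs, called \emph{seams}. Define $\bA(F)$ as the tensor product of the categories of these disks, taken relative to $\bB$ at each seam. It is generated by the tangles in $F$. Planar gluing defines a functor from $\bA(F)$ to the derived category of $\cB(F)$-modules.

As a module for one interval, $\bB(D)$ is a sum of representable modules. By the Yoneda lemma, gluing two disks along a seam therefore gives the category of their union. So adding a seam changes $\bA(F)$ by an equivalence. Any two systems of seams are related by isotopies and by adding and deleting seams. We call the resulting equivalences \emph{identifications}. We never need them to be independent of the chosen sequence of moves.

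\begin{lem}\label{lem:adjoint}
Let $f$ be a functor of compactly generated modules over one or several copies of $\bB$, and assume that $f$ preserves compact objects. Then $f^R$ is a module functor, and $(f\otimes_{\bB}\mathrm{id})^R\simeq f^R\otimes_{\bB}\mathrm{id}$.
\end{lem}

\begin{proof}
This is the usual argument for rigid categories \cite[Chapter 1, \S9]{GR}. The functor $f^R$ preserves colimits and is a lax module functor. Every tangle has both adjoints for concatenation, given by shifts of its reflection. So the lax structure is invertible on tangles, and these generate $\bB$. We thus have an adjunction of modules, which is preserved by relative tensor products.
\end{proof}

Apply this to concatenation $c_n:\bB(-,n)\otimes\bB(n,-)\to\bB(-,-)$. For $W\in\cB(m,n)$ we have $\Hom(WY,1_m)=\Hom(Y,W^\vee)$, where $W^\vee=q^{(m-n)/2}\overline W$. Hence
\begin{equation}\label{eq:cut}
c_n^R(1_m)=\int^{W\in\cB(m,n)}W\otimes W^\vee .
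\end{equation}

\begin{lem}\label{lem:rozansky}
Let $\gamma$ be a closed curve system in a connected unmarked surface $G$. The complex $\Hom_{\bA(G)}(\emptyset,\gamma)$ has finite dimensional homology in each $q$-degree, and its Euler characteristic is the bracket of $\gamma$ in $\partial(G\times D^2)$. It is non-negative if $\gamma$ has no contractible component.
\end{lem}

\begin{proof}
Write $G$ as a disk with bands, and let $G_0$ be the disk obtained by cutting the bands. The functor $i_G:\cV=\bA(G_0)\to\bA(G)$ sends $k$ to $\emptyset$, so $\Hom(\emptyset,-)=i_G^R$. It is obtained by tensoring one copy of $c_0$ for each band. By Lemma~\ref{lem:adjoint}, $i_G^R$ replaces the $m_e$ strands in each band $e$ by $c_0^R(1_{m_e})$.

Compute \eqref{eq:cut} by the normalized bar complex on crossingless matchings. Each bar factor has positive $q$-degree, which gives finiteness. The Euler characteristic of the bar complex is the geometric series for the inverse Gram matrix, which gives the sum over dual bases.

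For the last claim, put $\gamma$ in minimal position. It is cut into $\sum m_e$ arcs, none of which returns to the same end of a band. After capping, each circle contains at least two of these arcs. So there are at most $\frac12\sum m_e$ circles, and this is compensated by the shifts in $W^\vee$.
\end{proof}

\subsection{The category of the annulus}\label{ssec:annulus}
Let $\bA$ be the category of the unmarked annulus. It is generated by the curves $V^n$. The closure functor $\tr_n:\bB(n,n)\to\bA$ is obtained from $c_n$ by tensoring. By Lemma~\ref{lem:adjoint} and \eqref{eq:cut}, the objects $V^n$ are compact, and
\begin{equation}\label{eq:trace}
\tr_n^R\tr_m(T)=\int^{W}W^\vee TW,\qquad
\Hom(V^n,\tr_mT)=\int^{W}\Hom(W,TW),
\end{equation}
where $W\in\cB(m,n)$. In particular, $\Hom(V^n,V^m)$ is non-negative.

Let $\mathbf I_n\subset\bB(n,n)$ be generated by the tangles with fewer than $n$ through strands. We use the projectors $P_n$ of Cooper and Krushkal \cite{CK}, in the conventions of \cite{Hog}. They have the following properties.
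\begin{itemize}
\item[(P1)] There is a map $1_n\to P_n$ with fiber in $\mathbf I_n$, and $P_n$ annihilates $\mathbf I_n$ on both sides. Its Euler characteristic is the Jones--Wenzl projector.
\item[(P2)] Adding a negative kink to a cable carrying $P_n$ acts by the shift $t^{n^2/2}q^{n^2/2+n}$.
\item[(P3)] We have $P_0=1_0$ and $P_1=1_1$. For $n\ge2$, put $Y_m=(P_{n-1}\sqcup1)e_{n-1}\cdots e_{n-m}$, where the $e_a$ are the Temperley--Lieb generators. Then $P_n$ is a convolution of a sequence
\[
Y_0\leftarrow qY_1\leftarrow\dots\leftarrow q^{n-1}Y_{n-1}\leftarrow\cdots
\]
whose first map is the saddle. The term in position $p\ge n$ is $q^jY_m$, for some $j\ge p$ and $1\le m<n$.
\end{itemize}
By induction, (P3) shows that $P_n$ has finitely many terms in each homological degree $i$, and that they have the form
\begin{equation}\label{eq:terms}
t^iq^jY,\qquad j\ge i,\qquad Y\text{ a circle-free product of at most }i\text{ generators }e_a .
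\end{equation}
The only term with $i=0$ is $1_n$. By (P1), $T\mapsto P_nT$ is the localization of $\bB(n,n)$ with kernel $\mathbf I_n$. Put $\cE_n=\End(P_n)\simeq\Hom(1_n,P_n)$. Then $\chi(\cE_n)=q^n[n+1]$.

Call a sequence of complexes \emph{uniform} if they are non-negative, their homology is finite dimensional in each $q$-degree, and for each $i$ the dimension and the $q$-degrees of $H_i$ are bounded along the sequence.

\begin{lem}\label{lem:uniform}
The sequence $\cE_n$ is uniform, and $\cE_n$ equals $k$ in $q$-degree zero.
\end{lem}

\begin{proof}
Only the bounds independent of $n$ are not immediate from \eqref{eq:terms}. Apply $\Hom(1_n,-)$ to (P3). The terms $Y_m$ with $m\ge2$ give zero, since closing the last strand leaves a turnback on $P_{n-1}$. The first map becomes
\[
q^2\cE_{n-1}\to\cE_{n-1}\otimes k[x]/(x^2),\qquad u\mapsto u\otimes x+xu\otimes1 .
\]
It is injective with cokernel $\cE_{n-1}$. The remaining terms lie in homological degrees at least $n$. Thus $H_i\cE_n\cong H_i\cE_{n-1}$ for $i\le n-2$.
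\end{proof}

\section{Ribbon surfaces and the Kirby color}\label{sec:kirby}
We first insert objects of $\bA(F)$ along a knotted surface $F$. We then define the Kirby color and check the handle moves which involve no $3$-handles.

\subsection{Insertion along a ribbon surface}
A \emph{ribbon surface} in $G\times I$ is an embedded oriented surface $F$ without closed components. After an isotopy, it projects to $G$ by an orientation preserving immersion, whose double points form small squares where two bands cross. The surface framing of a curve in $F$ is then its blackboard framing.

Let $D$ be a marked disk. A ribbon surface $F\subset D\times I$, ending on the marked intervals, is \emph{simple} if its double in $S^3=(D\times I)\cup\overline{(D\times I)}$ is isotopic to a subsurface of a two-sphere. Examples are unions of flat surfaces at different heights, and anything isotopic to such a union. The ends of $F$ are its marked intervals. Juxtaposition of tangles lets us regard $\bB(D)$ as a module for the copies of $\bB$ at these ends.

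\begin{lem}\label{lem:local}
If $F$ is simple, there is a module functor $\bA(F)\to\bB(D)$ which acts on tangles by $T\mapsto\kh T$ and on cobordisms by the Khovanov maps, with the module structure given by planar gluing. These data on the homotopy category determine it up to equivalence. It is unchanged by isotopies of $F$ fixing the ends, and it is compatible with cutting $F$ into simple pieces.
\end{lem}

\begin{proof}
Let $S,T\subset F$ have the same number of endpoints on each end of $F$. Since $F$ is simple, $\overline S\cup T$ is a zero-framed unlink. So $\Hom(\kh S,\kh T)$ has homology only in homological degree zero. The objects $\kh T$ therefore span a submodule $\mathcal X$ of $\bB(D)$ which consists of \emph{ordinary} graded linear categories.

A module functor out of $\bA(F)$ is the same as a balanced module functor on the Bar-Natan categories of the disks of $F$. If its values lie in $\mathcal X$, this is ordinary categorical data, and the same holds for equivalences between such functors.

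The Khovanov maps provide these data. They are isotopy invariant and compatible with planar gluing. They respect the local relations, because each relation can be moved away from the crossings. An isotopy of $F$ induces isomorphisms of the objects $\kh T$, and these are natural by functoriality. The last assertion follows from uniqueness.
\end{proof}

Now let $F\subset G\times I$ be any ribbon surface. A system of seams on $G$ is \emph{adapted} if $F$ is simple over each disk. To find one, join the crossings to $\partial G$ by disjoint arcs, cut off a thin neighborhood of each arc, and cut the rest of $G$ in any transverse way. Give $F$ the preimages of these seams, and further seams if necessary. Tensoring the functors of Lemma~\ref{lem:local} defines
\[
\Phi_F:\bA(F)\to\bA(G).
\]
It sends a curve in $F$, possibly with a complex inserted in a rectangle, to the Khovanov complex of its image in $G$.

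\begin{prop}\label{prop:ribbon}
Up to identifications of source and target, $\Phi_F$ is independent of these choices and depends only on the isotopy class of $F$. If $F'\subset F$ is a subsurface and $\iota:\bA(F')\to\bA(F)$ is its functor, then $\Phi_{F'}\simeq\Phi_F\circ\iota$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:local}, passing to an adapted refinement does not change $\Phi_F$. This takes care of the seams in the crossingless part.

Suppose that the arc from a crossing is replaced by a disjoint arc. Then $F$ is simple over a neighborhood of their union, and both choices refine the system which cuts out this neighborhood. Any two systems of arcs are related by such replacements. Indeed, surgery at the last intersection point along an arc of the second system reduces the number of intersections.

Isotopic ribbon surfaces are related by isotopies of $G$ and by local moves. These are the second and third Reidemeister moves on bands, cancellation of two kinks, and passing a band over or under a vertex. Join the disk of such a move to $\partial G$ by an arc. Over a neighborhood of their union, $F$ is simple before and after the move, so Lemma~\ref{lem:local} applies.

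The last assertion follows from the uniqueness in that lemma, one disk at a time.
\end{proof}

\subsection{The Kirby color}
Let $F$ be an unmarked surface with planar components. The TQFT defines a functor $\ev:\bA(F)\to\cV$. It agrees with $\Phi_F$ for any embedding of $F$ in a disk.

\begin{defn}
The \emph{Kirby color} of $F$ is $\omega_F=\ev^R(k)$. Thus $\Hom(\gamma,\omega_F)=\ev(\gamma)^*$ for every curve system $\gamma$. For the annulus we write $\omega$. Regard a Kirby diagram $L\subset G\times I$ as a union of annuli, so that $\omega_L=\omega^{\otimes r}$, and put
\[
\Omega(L)=\Hom_{\bA(G)}\bigl(\emptyset,\Phi_L(\omega_L)\bigr).
\]
\end{defn}

Consider the vector group $\bH_F=H^1(F;\Ga)$, with linear coordinates of $q$-degree $-2$. Let $\alpha\in\bH_F$ act on $\ev(\gamma)$ by multiplying the factor of each circle $c$ by $1+\alpha(c)x$. In characteristic two this does not depend on an orientation of $c$. It commutes with dots, births and deaths. It also commutes with saddles, because $\alpha$ is additive and $x^2=0$.

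So $\bH_F$ acts on the functor $\ev$. The action is polynomial on each $\ev(\gamma)$, and hence gives a coaction $\omega_F\to\omega_F\otimes k[\bH_F]$. It follows that $H\Omega(L)$ is a graded rational representation of $\bH_L\cong\Ga^r$.

Identifications commute with $\ev$, so they preserve $\omega_F$ and this action. For $F'\subset F$ we have $\ev\circ\iota\simeq\ev$, hence $\omega_{F'}=\iota^R\omega_F$. We obtain a map
\begin{equation}\label{eq:mate}
\iota(\omega_{F'})\to\omega_F ,
\end{equation}
which is equivariant with respect to the restriction $\bH_F\to\bH_{F'}$.

\begin{lem}\label{lem:slide}
If $F$ is a pair of pants and $F'$ is a collar of two of its boundary circles, then \eqref{eq:mate} is an equivalence.
\end{lem}

\begin{proof}
Cut $F$ along one seam into annuli $N_1$ and $N_2$, each containing one of the two circles. Filling in these circles gives marked disks $D_a$ and module functors $f_a:\bA(N_a)\to\bB(D_a)$, with $\ev=f_1\otimes_{\bB}f_2$. By Lemma~\ref{lem:adjoint}, $\omega_F$ is the image of $f_1^R(\emptyset)\otimes f_2^R(\emptyset)$. On tangles without endpoints, $f_a$ is the functor $\ev$ of the annulus. So $f_a^R(\emptyset)=\omega$, and the counits of the adjunctions agree.
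\end{proof}

\subsection{Handle moves}
Two Kirby diagrams are \emph{$2$-equivalent} if they are related by isotopies of attaching maps, slides of $1$- and $2$-handles, and creation or cancellation of $1$--$2$ pairs.

\begin{prop}\label{prop:moves}
If $L$ and $L'$ are $2$-equivalent, there is a bigraded isomorphism $H\Omega(L)\cong H\Omega(L')$. It is equivariant for a vector group which surjects linearly onto both $\bH_L$ and $\bH_{L'}$.
\end{prop}

\begin{proof}
Write $G$ as a disk with bands, and let $L$ run through the bands in parallel strands. Let $\Gamma^+\supset L$ be the ribbon surface obtained by adding one rectangle in each band, containing these strands. Cutting the bands gives a ribbon surface $\Gamma$ over the disk $G_0$. Each rectangle becomes two small disks, the \emph{feet} of the $1$-handle. Thus $\Gamma$ is the usual picture of the handlebody in ball notation.

By the calculus of such pictures \cite[\S\S4.2, 5.1]{GS}, it suffices to treat the following moves.
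\begin{enumerate}
\item Isotopy of $L$ in $G\times I$, and change of the band decomposition of $G$. This includes pushing a crossing or a turnback through a $1$-handle, and sliding a $1$-handle over an adjacent one.
\item Isotopy of $\Gamma$ in $S^3$. This includes moving and rotating the feet, and swinging a strand around a foot.
\item Sliding a $2$-handle over another.
\item Boundary connected sum with the diagram consisting of an annulus and its core.
\end{enumerate}

Move (1) is covered by Proposition~\ref{prop:ribbon}.

For (2), let $i_\Gamma:\bA(\Gamma)\to\bA(\Gamma^+)$ be the functor which rejoins the feet. Both $i_\Gamma$ and $i_G$ are obtained by tensoring copies of $c_0$ over the bands. Both $\Phi_\Gamma$ and $\Phi_{\Gamma^+}$ are obtained by tensoring one and the same module functor over the complement of the bands. Lemma~\ref{lem:adjoint} therefore gives $i_G^R\Phi_{\Gamma^+}\simeq\Phi_\Gamma i_\Gamma^R$, and so
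\[
\Omega(L)\simeq\Phi_\Gamma\bigl(i_\Gamma^R\,\iota(\omega_L)\bigr).
\]
Now apply Proposition~\ref{prop:ribbon} to $\Gamma$, using seams which avoid the feet. The resulting identifications of $\bA(\Gamma)$ extend to $\bA(\Gamma^+)$ and commute with $i_\Gamma$. They preserve $\iota(\omega_L)$ and its group action, by the same proposition applied to $L\subset\Gamma^+$.

For (3), the two annuli and the band of the slide form a pair of pants. The attaching circles before and after the slide are two different pairs of its boundary circles. Let $F$ be the union of this pair of pants and the other annuli. By Lemma~\ref{lem:slide},
\[
\Phi_L(\omega_L)\simeq\Phi_F(\omega_F)\simeq\Phi_{L'}(\omega_{L'}),
\]
equivariantly for $\bH_L\cong\bH_F\cong\bH_{L'}$.

For (4), the proof of Lemma~\ref{lem:rozansky} shows that $\Omega$ takes boundary connected sums to tensor products. The new factor is $\Hom(\emptyset,\omega)=k$, and the new copy of $\Ga$ acts trivially on it.

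For a sequence of moves, take the fiber product of the groups involved.
\end{proof}

\section{The partition function $Z$}\label{sec:Z}
In this section we compute the Euler characteristic of $\Omega(L)$, study the zero-framed unknot, and prove Theorem~\ref{thm:main}.

\subsection{Expansion in projectors}
Put $\Delta_n=\tr_n(P_n)$ and $R_n=\End(\Delta_n)$. A bar over an algebra denotes the cone of its unit.

\begin{prop}\label{prop:expansion}
Every $T\in\bA$ has a filtration whose $n$th quotient is in turn filtered with associated graded
\[
\Delta_n\otimes N_n\otimes M_n(T),\qquad N_n=\bigoplus_{p\ge0}(t\overline R_n)^{\otimes p},\qquad M_n(T)=\Hom(1_n,P_n\tr_n^RT).
\]
The sequence $N_n$ is uniform and $\chi(N_n)=1$. Moreover, $M_n(\omega)\simeq q^{-n}\cE_n$, and $M_n(V^m)$ is non-negative.
\end{prop}

\begin{proof}
Let $\bA_{<n}$ be generated by the $V^m$ with $m<n$. Let $T_{<n}\to T$ be the counit for the right adjoint of its inclusion. Since the generators are compact, $T$ is the colimit of the $T_{<n}$.

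The functor $\tr_n$ maps $\mathbf I_n$ into $\bA_{<n}$. By \eqref{eq:trace} and (P1), $\Hom(V^m,\Delta_n)=0$ for $m<n$. Hence $\Delta_n=V^n/(V^n)_{<n}$. This object compactly generates the right orthogonal of $\bA_{<n}$ in $\bA_{<n+1}$. Therefore
\[
T_{<n+1}/T_{<n}\simeq\Delta_n\otimes_{R_n}\Hom(V^n,T/T_{<n}).
\]
By \eqref{eq:trace}, $\tr_n^R$ maps $\bA_{<n}$ into $\mathbf I_n$. By adjunction, it maps the right orthogonal of $\bA_{<n}$ into that of $\mathbf I_n$. So $\tr_n^R(T/T_{<n})\simeq P_n\tr_n^RT$, and the last factor above is $M_n(T)$. The normalized bar construction gives the second filtration.

By \eqref{eq:trace}, $R_n=\int^W\Hom(W,P_nW)$. This is the Hochschild complex of the quotient $\bB(n,n)/\mathbf I_n$, which is the category of $\cE_n$-modules. So $R_n$ is filtered with quotients $\cE_n\otimes(t\overline\cE_n)^{\otimes p}$. Each factor $t\overline\cE_n$ raises both degrees by at least one. By Lemma~\ref{lem:uniform}, the sequence $R_n$ is therefore uniform and equals $k$ in $q$-degree zero. The same argument then shows that $N_n$ is uniform. With $\epsilon=\chi(\cE_n)$, we get
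\[
\chi(R_n)=\epsilon\sum_{p\ge0}(1-\epsilon)^p=1,\qquad\text{and hence}\qquad\chi(N_n)=1 .
\]

The Frobenius pairing gives $\Hom(W,\tr_n^R\omega)=\ev(\tr_nW)^*=q^{-n}\Hom(W,1_n)$, naturally in $W$. So $\tr_n^R\omega=q^{-n}1_n$, and $M_n(\omega)\simeq q^{-n}\cE_n$.

Finally, $M_n(V^m)$ is filtered by the complexes $t^iq^j\Hom(\tr_n\overline Y,V^m)$, with $t^iq^jY$ as in \eqref{eq:terms}. The curve $\tr_n\overline Y$ has at most $i\le j$ contractible components. So these complexes are non-negative.
\end{proof}

The \emph{colored Khovanov complex} of $L$ is
\[
C(L;\bn)=\Hom\bigl(\emptyset,\Phi_L(\Delta_{n_1}\otimes\dots\otimes\Delta_{n_r})\bigr).
\]
If $G$ is a disk, this is the complex of Cooper and Krushkal. By \eqref{eq:terms} and Lemma~\ref{lem:rozansky}, its homology is bounded below in both degrees and finite dimensional in each $q$-degree. Its Euler characteristic is $\langle L;\bn\rangle$.

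\begin{defn}\label{def:tame}
The diagram $L$ is \emph{tame} if the homological degrees of $HC(L;\bn)$ are bounded below independently of $\bn$, and the lowest $q$-degree of $q^{-|\bn|}HC(L;\bn)$ tends to infinity with $|\bn|$.
\end{defn}

\begin{cor}\label{cor:euler}
If $L$ is tame, then $H\Omega(L)$ is bounded below in both degrees and finite dimensional in each $q$-degree. The series $Z(L)$ converges and equals $\chi(\Omega(L))$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:expansion} on each component. This gives an iterated filtration of $\Omega(L)$ with associated graded
\[
\bigoplus_{\bn}q^{-|\bn|}C(L;\bn)\otimes\bigotimes_l\bigl(N_{n_l}\otimes\cE_{n_l}\bigr).
\]
The factors $N_n\otimes\cE_n$ are non-negative. So by tameness only finitely many $\bn$ contribute below any given $q$-degree. It remains to note that $\chi(q^{-n}N_n\otimes\cE_n)=[n+1]$.
\end{proof}

\subsection{Negative diagrams}
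We use the notation $\kappa_l$, $c$, $\sigma$ and $Q$ of Section~\ref{ssec:results}.

\begin{lem}\label{lem:degree}
The object $\Phi_L(\Delta_{n_1}\otimes\dots\otimes\Delta_{n_r})$ is filtered by objects $t^iq^j\gamma$, where $\gamma\subset G$ has no contractible component and
\[
i\ge\tfrac12Q(\bn),\qquad j\ge\tfrac12Q(\bn)+\sum_l\kappa_ln_l-\sigma(\bn).
\]
In particular, negative diagrams are tame.
\end{lem}

\begin{proof}
Remove the kinks by (P2), and expand the crossings and the projectors. Consider the all-$A$ state, with the identity term of each projector. It has homological shift $\frac12Q$ and $q$-shift $\frac12Q+\sum\kappa_ln_l$, and it has $\sigma(\bn)$ contractible circles.

Any other term is obtained from this one by some number $p$ of saddles. By \eqref{eq:terms}, both of its shifts are larger by at least $p$. A saddle changes the number of contractible circles by at most one. Replacing each contractible circle by $q\oplus q^{-1}$ gives the bounds. Tameness follows from Lemma~\ref{lem:rozansky}.
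\end{proof}

\subsection{The zero-framed unknot}
Let $U$ be the zero-framed unknot, and put $E=H\Omega(U)=H\ev(\omega)$. This is a representation of $\Ga=\operatorname{Spec}k[s]$, whose action we denote by $g_s$. Let $E^0\subset E$ be the subspace of invariants.

\begin{prop}\label{prop:unknot}
There is an isomorphism of graded representations $E\cong E^0\otimes k[s]$. The space $E^0$ is non-zero, lies in homological degrees $i\ge0$, and is finite dimensional in each homological degree.
\end{prop}

\begin{proof}
A curve system $\gamma$ in the annulus, a vector $v\in\ev(\gamma)$ and a functional $u\in\ev(\gamma)^*=\Hom(\gamma,\omega)$ define a class $[v,u]\in E$. For an annular cobordism $f$ we have $[fv,u]=[v,uf]$. The empty curve gives an invariant class $\mathbf 1$. It is non-zero, because the counit $\ev(\omega)\to k$ sends it to $1$.

Apply \eqref{eq:mate} to two concentric annuli inside the annulus. This gives an equivariant product $E\otimes E\to E$. The class $\mathbf 1$ is a left unit, since multiplication by it is \eqref{eq:mate} for a single annulus.

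Let $\varepsilon$ be the counit of $k[x]/(x^2)$. Take $\gamma=V^2$ and $a=[1\otimes x,\varepsilon\otimes\varepsilon]$. Moving the dots from the functional to the vector gives
\[
g_sa=a+s\,[x\otimes x,\varepsilon\otimes\varepsilon]=a+s\mathbf 1 .
\]
Here the second equality holds because $x\otimes x$ is the image of $1$ under the dotted annulus $\emptyset\to V^2$. So left multiplication $\ell$ by $a$ satisfies $g_s\ell=(\ell+s)g_s$.

It follows that $s^p\otimes e\mapsto\ell^pe$ is an equivariant retraction $k[s]\otimes E\to E$. Thus $E$ is an injective representation. A graded projection $E\to E^0$ induces an equivariant map $E\to E^0\otimes k[s]$ which is an isomorphism on invariants. Every non-zero representation of $\Ga$ has a non-zero invariant, so this map is injective. It splits because $E$ is injective. The complement has no invariants, so it vanishes.

By Proposition~\ref{prop:expansion}, $\ev(\omega)$ has an iterated filtration with associated graded
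\[
\bigoplus_{n\ge0}q^{-2n}\,\cE_n\otimes N_n\otimes\cE_n .
\]
Fix $i$. By uniformity there is a constant $b_i$ such that $H_i$ of the $n$th summand has dimension at most $b_i$ and lies in $q$-degrees between $-2n$ and $-2n+b_i$. Hence $E_{i,j}$ vanishes for large $j$, and its dimension is bounded independently of $j$. Since $E_{i,j}\cong\bigoplus_{p\ge0}E^0_{i,j+2p}$, the space $\bigoplus_jE^0_{i,j}$ is finite dimensional.
\end{proof}

\subsection{Smooth invariance}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (a) and (b) follow from Proposition~\ref{prop:moves}, Corollary~\ref{cor:euler} and Lemma~\ref{lem:degree}. We prove (c).

By Cerf's theorem \cite[Theorem 4.2.12]{GS}, the two handle decompositions are related by isotopies, slides and cancelling pairs. The manifold is connected and has non-empty boundary, so no additional $0$- or $4$-handles are needed \cite[\S4]{GK}. After slides, creating or cancelling a $2$--$3$ pair adds or removes a split copy of $U$ \cite[\S5.1]{GS}. Neither decomposition has $3$-handles, so there are equally many creations and cancellations, say $b$. Add all the created unknots at the start, and keep the cancelled ones until the end. This shows that $L\sqcup U^{\sqcup b}$ and $L'\sqcup U^{\sqcup b}$ are $2$-equivalent.

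Proposition~\ref{prop:moves} gives an isomorphism
\begin{equation}\label{eq:stable}
H\Omega(L)\otimes E^{\otimes b}\cong H\Omega(L')\otimes E^{\otimes b}
\end{equation}
of representations of a vector group $\widetilde\bH$. This group acts on the two copies of $E^{\otimes b}$ through two linear surjections $\widetilde\bH\to\Ga^b$. Their kernels have the same dimension, so they have a common linear complement $\bH$.

By Proposition~\ref{prop:unknot}, each copy of $E^{\otimes b}$ is isomorphic to $(E^0)^{\otimes b}\otimes k[\bH]$ as a representation of $\bH$. For every representation $M$ we have $(M\otimes k[\bH])^{\bH}\cong M$. Taking $\bH$-invariants in \eqref{eq:stable} therefore gives
\[
H\Omega(L)\otimes(E^0)^{\otimes b}\cong H\Omega(L')\otimes(E^0)^{\otimes b}.
\]
By Corollary~\ref{cor:euler} and Proposition~\ref{prop:unknot}, all factors have Poincar\'e series in the integral domain $\Z((q^{1/2}))((t^{1/2}))$. The series of $E^0$ is non-zero. Cancelling it shows that $H\Omega(L)\cong H\Omega(L')$.
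\end{proof}

\section{Exotic contractible manifolds}\label{sec:exotic}
We now construct the manifolds $W_{v,w}$ and prove Theorem~\ref{thm:exotic}.

Let $w\ge3$ be odd. Take $w$ concentric circles in a planar annulus, and join each consecutive pair by a clasp. That is, cut both circles open, join the two ends on each side of the cut, and hook the resulting arcs together with two crossings. Place the clasps at distinct angles. Choose the crossings so that their $A$-smoothings restore the two circles and leave one small circle between them.

The result is a knot $K_w$, which runs from the innermost circle to the outermost and back. Consecutive circles are traversed in opposite directions, so its winding number is $\pm1$. Its $2(w-1)$ crossings are positive. We add $\kappa=2(w-1)$ negative kinks, so that $K_w$ has framing zero in $S^3$.

Let $K_{v,w}$ be the satellite in the solid torus with pattern $K_v$ and companion $K_w$. Regard it as a Kirby diagram on the annulus, and define
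\[
W_{v,w}=X_{K_{v,w}} .
\]
This manifold is contractible, since the winding number is $\pm1$.

\begin{lem}\label{lem:homeo}
The manifolds $W_{v,w}$ and $W_{w,v}$ are homeomorphic.
\end{lem}

\begin{proof}
Let $J_w\subset S^3$ be the axis of the annulus containing $K_w$. The distance from the center of the annulus has one maximum and one minimum on each of $J_w$ and $K_w$. So $J_w\cup K_w$ is a two-bridge link. Such a link has a symmetry exchanging its components and a symmetry reversing both of them \cite[Chapter 12]{BZ}.

The boundary of $W_{v,w}$ is zero surgery on both components of $J_w\cup K_{v,w}$. This link is the splice of $J_w\cup K_w$ and $J_v\cup K_v$ along $K_w$ and $J_v$. The symmetries identify it with the splice along $J_w$ and $K_v$, which is $J_v\cup K_{w,v}$. So the two boundaries are diffeomorphic. By Freedman's theorem, a compact contractible four-manifold is determined up to homeomorphism by its boundary \cite{FQ}.
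\end{proof}

\begin{lem}\label{lem:tame}
The diagram $K_{v,w}$ is tame.
\end{lem}

\begin{proof}
For $K_w$ we have $Q=0$ and $\sigma(n)=(w-1)n$. By Lemma~\ref{lem:degree}, $\Phi_{K_w}(\Delta_n)$ is filtered by objects
\begin{equation}\label{eq:pattern}
t^iq^jV^m\qquad\text{with } i\ge0\text{ and } j\ge(w-1)n .
\end{equation}
In particular, $C(K_w;n)$ is non-negative. By Proposition~\ref{prop:expansion}, so is $\Hom(\emptyset,\Phi_{K_w}(V^m))$ for every $m$.

In $C(K_{v,w};n)$, expand only the kinks, the crossings and the projector of the pattern $K_v$. By \eqref{eq:pattern}, this gives a filtration by complexes $t^iq^j\Hom(\emptyset,\Phi_{K_w}(V^m))$ with $i\ge0$ and $j\ge(v-1)n$. So $q^{-n}C(K_{v,w};n)$ has homology in degrees $i\ge0$ and $j\ge(v-2)n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
By Lemmas~\ref{lem:homeo} and~\ref{lem:tame}, it remains to compute $Z(W_{v,w})$. Write $K_w$ colored by $S_n$ as $\sum_\nu c^w_{n\nu}S_\nu$ in the skein of the solid torus. By \eqref{eq:pattern}, $c^w_{n\nu}=O(q^{(w-1)n})$. Also $c^w_{n\nu}=0$ unless $n\equiv\nu\pmod 2$. We have
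\begin{equation}\label{eq:double}
Z(W_{v,w})=\sum_{n,\nu\text{ even}}[n+1]\,c^v_{n\nu}\,c^w_{\nu0},
\end{equation}
and the term $(n,\nu)$ has order at least $(v-2)n+(w-1)\nu$. The terms with $n=0$ sum to $1$. Among the others, only $[3]\,c^v_{2,0}$ can have order at most $2v-4$.

To compute it, place a projector on every edge of the $2$-cable. Expanding the four crossings of a cabled crossing, and discarding turnbacks, gives
\[
q^{-2}\bigl(T_0-(q+q^3)\,T_1+q^4\,T_2\bigr).
\]
Here $T_0$ is the cabled $A$-smoothing, and $T_p$ is obtained from it by $p$ nested saddles. The $2(v-1)$ kinks contribute $q^{8(v-1)}$. So choosing $T_0$ at every crossing gives
\[
q^{4(v-1)}\,[3]^{\,v-1}\,S_2^{\,v}.
\]
The coefficient of $S_0$ in this element is $m_vq^{2(v-1)}$ plus terms of higher order.

Every other choice has strictly higher order. To see this, expand the projectors as $1-e_1/[2]$. Each saddle, whether from a crossing or from a projector, raises the order of the coefficient by at least one, and creates at most one contractible circle. Perform a saddle from some $T_p$ with $p\ge1$ first. It merges a small circle with an essential one, and so \emph{lowers} the number of contractible circles.

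Thus $[3]\,c^v_{2,0}=m_vq^{2v-4}+O(q^{2v-3})$, and \eqref{eq:double} gives the stated formula. The remaining assertions follow from Theorem~\ref{thm:main}(c) and the multiplicativity of $Z$.
\end{proof}

\begin{rmk}
For $v\neq w$, the manifolds $W_{v,w}$ and $W_{w,v}$ remain non-diffeomorphic after boundary connected sum with any $X$ which has a tame diagram and satisfies $Z(X)\ne0$. This applies to the $(-1)$-framed unknot, whose series has the unique lowest term of order $-\frac12$ at $n=1$. So they stay exotic after any number of blow-ups. After a blow-up, the signature also excludes orientation reversing diffeomorphisms.
\end{rmk}

\end{document}
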